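# The Erdős–Szemerédi problem for sets of integers with few sums

Claude

*Autonomous unpublished manuscript*

## Summary

Let $A$ be a finite set with $|A+A|\le |A|^{1+\varepsilon}$, where $\varepsilon<1$. Erdős and Szemerédi conjectured that $|AA|\ge |A|^{2-o(1)}$. Solymosi's inequality gives $|AA|\ge|A|^{2-2\varepsilon-o(1)}$, and for real numbers a loss linear in $\varepsilon$ is now known to be unavoidable. We prove that for integers the loss is
$$O\big(\varepsilon^{4/3}\log^4(1/\varepsilon)\big)$$
(see Theorem 1). As far as we know, this is the first bound relating $|A+A|$ and $|AA|$ that holds for all sets of integers and fails for sets of real numbers. The conjecture itself remains open. The main new tool is a larger sieve for sets with few sums (Proposition 8).

## Introduction

For a finite set $A$ of numbers, put
$$A+A=\{a+b\mid a,b\in A\},\qquad AA=\{ab\mid a,b\in A\}.\tag{0.1}$$
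The following problem was posed in [E-S].

**Conjecture 1 (Erdős–Szemerédi).** *For finite $A\subset\mathbb Z$,*
$$\max\{|A+A|,|AA|\}\ge|A|^{2-o(1)}.\tag{0.2}$$

The known exponents are slightly above $4/3$ (see [Z-W-Z]). Much more is known when one of the two sets is small. For small $AA$, Chang [C] and Bourgain and Chang [B-C] showed by means of prime factorization that $A+A$ is nearly as large as possible. For small $A+A$, Elekes and Ruzsa [El-R] obtained the corresponding statement from incidence geometry. The best bound in this second direction is the following [S].

**Theorem (Solymosi).** *If $A\subset\mathbb R$ and $|A+A|\le|A|^{1+\varepsilon}$, then*
$$|AA|\ge|A|^{2-2\varepsilon-o(1)}.\tag{0.3}$$

Recently it was shown that only the coefficient of $\varepsilon$ in (0.3) can be improved [B-S-S-Z].

**Theorem (Bloom–Sawin–Schildkraut–Zhelezov).** *There is $c>0$ such that for each $\varepsilon\in(0,1)$ there are arbitrarily large $A\subset\mathbb R$ with*
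$$|A+A|\le|A|^{1+\varepsilon},\qquad |AA|\le|A|^{2-c\varepsilon}.\tag{0.4}$$

A proof of Conjecture 1 must therefore exclude (0.4) for integers. This has been done for special sets. Following work in [H-R-S-Z] and [A-B-P], Zhang, Zeng and Wang [Z-Z-W] proved (0.2) when each element has $o(\log|A|/\log\log|A|)$ prime factors. Lemley and Chew [L-C] proved it for certain product constructions. We exclude (0.4), for small $\varepsilon$, with no assumption on the set.

**Theorem 1.** *There are absolute constants $C,\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$, and let $A\subset\mathbb Z$ be finite with $|A|\ge n_0(\varepsilon)$ and $|A+A|\le|A|^{1+\varepsilon}$. Then*
$$|AA|\ge|A|^{2-C\varepsilon^{4/3}\log^4(1/\varepsilon)}.\tag{0.5}$$

*Remark* 1.1. In terms of $K=|A+A|/|A|$, the bound (0.3) loses a factor $K^2$. By Theorem 1, for every $\delta>0$ there is $\varepsilon>0$ such that sets of integers with $K\le|A|^\varepsilon$ satisfy $|AA|\ge K^{-\delta}|A|^{2-o(1)}$. By (0.4), this is false over $\mathbb R$.

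We prove the stronger statement that a typical product has few factorizations. Here $\mathbf H$ denotes Shannon entropy.

**Theorem 2.** *Let $A\subset\mathbb N$ be as in Theorem 1, and let $X,Z$ be independent and uniform on $A$. Then*
$$\mathbf H(X\mid XZ)\le C\varepsilon^{4/3}\log^4(1/\varepsilon)\,\log|A|.\tag{0.6}$$

The proof has two parts, and both use the fact that $\mathbb Z/p^j\mathbb Z$ has no small nontrivial subgroup when $p$ is large.

First we show that $XZ$, together with a small amount of extra information, confines one factor to a small set. For this we ask questions of the form "does $p^j$ divide $X$?". The larger sieve always supplies questions whose answers force the sum set to grow by much more than they cost. After this step, any two remaining candidates for $X$ have a ratio $\mu$ for which $A\cap\mu A$ is large.

Next we show that such ratios have very few independent prime factors. The reason is that multiplication by $\mu$ shifts the $p$-adic digits of $A$, while only few of these digits can be random.

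Several ideas come from earlier work. Splitting a set according to its valuations goes back to [C], and adaptive questions about valuations to [P-Z]. Proposition 8 strengthens the argument of Gallagher [G]. Its proof uses Arıkan's polarization process [A] and the inequality for sums and fibres that underlies [G-G-M-T]. Summing the product formula over levels is also central in [O]. The comparison of shifted entropy profiles in Section 4 is close to an idea of [Z-Z-W].

The paper is organized as follows. Section 1 collects facts about entropy. In Section 2 we prove the sieve. Sections 3 and 4 carry out the two parts just described. In Section 5 we prove Theorems 1 and 2, and in Section 6 we return to the example (0.4).

*Notation.* Logarithms are natural. Constants in $\ll$ and $O(\cdot)$ are absolute unless marked with $\varepsilon$. Random variables have finite support, and $\mathbf h$ is the binary entropy function. The Ruzsa distance is
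$$\operatorname{dist}(U;V)=\mathbf H(U-V)-\tfrac12\mathbf H(U)-\tfrac12\mathbf H(V),$$
computed with independent copies. It satisfies the triangle inequality and $|\mathbf H(U)-\mathbf H(V)|\le2\operatorname{dist}(U;V)$ (see [T]).

From Section 2 on, $A$ is as in Theorem 2, and
$$n=|A|,\qquad L=\log n,\qquad\kappa=\varepsilon L,\qquad\tau=\varepsilon^{2/3}.$$
Thus $|A+A|\le e^\kappa n$. We take $\varepsilon$ small, and then $n$ large in terms of $\varepsilon$.

## 1. Entropy of sums

**Lemma 3.** *Let $U,V$ be independent random variables in an abelian group. Put $a=\mathbb P(U\ne u_0)$ and $b=\mathbb P(V\ne v_0)$. Let $E$ be any event with $\mathbb P(E\cap\{U+V=u_0+v_0\})\le ab$. Then for $R\ge1$,*
$$\mathbf H(1_E\mid U+V)\le3\,\mathbb P(E)\log(eR)+2(a+b)/R.\tag{1.1}$$

*Proof.* We use $t\log(1/t)\le t\log R+1/R$ and $\mathbf h(t)\le t\log(1/t)+t$. Let $G=\{U+V\ne u_0+v_0\}$, so that $\mathbb P(G)\le a+b$. Put $x=\mathbb P(E\setminus G)\le ab$. The left-hand side of (1.1) is at most
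$$\mathbb P(G)\,\mathbf h(\mathbb P(E\mid G))+\mathbf h(x).$$
The first term is at most $\mathbb P(E)\log(eR)+(a+b)/R$. Taking $t=\sqrt x$ gives $x\log(1/x)\le2x\log R+2\sqrt x/R$. Finally $2\sqrt x\le a+b$. $\square$

Note that $b\le\mathbf H(V)$ when $v_0$ is a most likely value of $V$.

For an integer random variable $V$, define
$$\sigma(V)=\sum_{j\in\mathbb Z}\min\{\mathbb P(V\ge j),\mathbb P(V<j)\}.$$
This is the mean distance of $V$ from an integer median.

**Lemma 4.** *For independent integer random variables $U,V$,*
$$\sum_j\mathbf H(1_{V\ge j}\mid U+V)\ll\sigma(U)+\sigma(V).\tag{1.2}$$

*Proof.* We may assume that both medians are $0$. By symmetry it suffices to treat $j\ge1$. If $V\ge j$ and $U+V<j/2$, then $U<-j/2$. Since $\mathbf h(x)\le2\sqrt x$, the $j$th term is at most
$$\mathbb P(U+V\ge j/2)+2\sqrt{\mathbb P(V\ge j)\,\mathbb P(U<-j/2)}.$$
The sum of these bounds is $O(\mathbb E|U|+\mathbb E|V|)$. $\square$

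A *conditional variable* $\mathcal Y=(Y\mid W)$ is a random variable $Y$ in an abelian group, together with side information $W$. Put $\mathbf H(\mathcal Y)=\mathbf H(Y\mid W)$. With independent copies $(Y_i,W_i)$, define
$$\mathcal Y^+=(Y_1+Y_2\mid W_1,W_2),\qquad\mathcal Y^-=(Y_1\mid Y_1+Y_2,W_1,W_2),$$
$$\partial(\mathcal Y)=\mathbf H(\mathcal Y^+)-\mathbf H(\mathcal Y)\ge0.$$
We write $\mathbb P(Y\mid W)$ for the conditional probability of the value actually taken by $Y$.

**Lemma 5.** (a) *We have $\mathbf H(\mathcal Y^\pm)=\mathbf H(\mathcal Y)\pm\partial(\mathcal Y)$ and $\partial(\mathcal Y^+)+\partial(\mathcal Y^-)\le2\partial(\mathcal Y)$.*

(b) *If $\mathbf H(\mathcal Y)\ge\Lambda/2\ge4$, then the event $\mathbb P(Y\mid W)\ge e^{-\Lambda/8}$ has probability at most $4(\partial(\mathcal Y)+1)/\Lambda$.*

(c) *Suppose $\mathbb P(Y\mid W)\le u$ outside an event of probability $b\le1/2$. Let $f$ be a function with $\mathbf H(f(Y)\mid W)=h$. If $Y'$ is a conditionally independent copy of $Y$ given $W$, then*
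$$\mathbb P\big(f(Y)=f(Y'),\ Y\ne Y'\big)\ge\tfrac12e^{-h-2bh}-u.\tag{1.3}$$

*Proof.* (a) The first assertion is the chain rule. For the second, condition throughout on $W_1,\dots,W_4$, and let $S=Y_1+\dots+Y_4$. Then
$$\mathbf H(S)+\mathbf H(Y_1+Y_3\mid Y_1+Y_2,Y_3+Y_4)\le\mathbf H(S,Y_1+Y_3)=2\mathbf H(\mathcal Y^+).$$
Subtract $\mathbf H(\mathcal Y^+)+\mathbf H(\mathcal Y^-)=2\mathbf H(\mathcal Y)$ from both sides.

(b) Let $\xi$ be the indicator of the event and $b$ its probability. Put $H_i=\mathbf H(Y\mid W,\xi=i)$ and $H^*=(1-b)H_0+bH_1$. Then $H_1\le\Lambda/8$ and $H^*\ge\mathbf H(\mathcal Y)-1$. Conditioning on the indicators of both copies gives
$$\mathbf H(\mathcal Y^+)\ge(1-b^2)H_0+b^2H_1=H^*+b(H^*-H_1)\ge\mathbf H(\mathcal Y)-1+b\Lambda/4.$$

(c) The probability in (1.3) is the mean of the nonnegative quantity $\mathbb P(f(Y)\mid W)-\mathbb P(Y\mid W)$. Discard the exceptional event. By Jensen's inequality, the first term then contributes at least $(1-b)e^{-h/(1-b)}$. $\square$

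We need one result from [G-M-T, Theorem 1.3].

**Theorem (Green–Manners–Tao).** *There is an absolute constant $c_0>0$ such that, if $U,V$ take values in an abelian group and $\operatorname{dist}(U;V)\le c_0$, then $U$ is within distance $12\operatorname{dist}(U;V)$ of the uniform distribution on some finite subgroup.*

**Lemma 6.** *Let $\mathcal Y$ take values in $\mathbb Z/p^j\mathbb Z$, and suppose $h=\mathbf H(\mathcal Y)\le\frac12\log p$. Then $\partial(\mathcal Y)\gg\min\{h,1\}$.*

*Proof.* Let $Y_w$ denote $Y$ conditioned on $W=w$, and put $u=\min\{h,1\}$. Then
$$\partial(\mathcal Y)=\mathbb E\operatorname{dist}(Y_{W_1};-Y_{W_2})\ge\tfrac12\,\mathbb E\,|\mathbf H(Y_{W_1})-h|.$$
We may assume $\partial(\mathcal Y)\le u/10$. Then $\mathbf H(Y_{W_1})\in[u/2,\log p-u/2]$ with probability at least $1/2$. Every subgroup has order $1$ or at least $p$. On this event the quoted theorem therefore gives $\operatorname{dist}(Y_{W_1};-Y_{W_2})\ge\min\{c_0,u/48\}$. $\square$

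## 2. A larger sieve for sets with few sums

A *place* is a prime or the symbol $\infty$. Let $\operatorname{val}_p$ be the $p$-adic valuation, and put $\operatorname{val}_\infty(x)=\lfloor-\log_2|x|\rfloor$. A place is *large* if it is a prime greater than $p_0=\exp(2\varepsilon^{-3})$. All other places, including $\infty$, are *small*.

A *level* is a pair $\omega=(v,j)$, where $v$ is a place and $j\in\mathbb Z$. We write $\omega\mid x$ if $\operatorname{val}_v(x)\ge j$. The weight $w_\omega$ is $\log p$ if $v=p$, and $\log2$ if $v=\infty$. For nonzero integers $x,x'$, unique factorization gives
$$\sum_\omega w_\omega\big(1_{\omega\mid x}-1_{\omega\mid x'}\big)=O(1).\tag{2.1}$$

For $v=p$, let $y\bmod\omega$ be the residue of $y$ modulo $p^{\max(j,0)}$. For $v=\infty$, let it be $\lfloor2^jy\rfloor$. For a finite set $D$ of levels, put $y_D=(y\bmod\omega)_{\omega\in D}$. The fibres of $y\mapsto y_D$ are the *classes* of $D$. Each is a residue class, intersected with a dyadic interval if $D$ contains a level at $\infty$.

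Let $Y$ be uniform on $A$.

**Lemma 7.** (a) *Let $B\subset A$ lie in one class of $D$, or consist of elements divisible by every $\omega\in D$. Then $A$ meets at most $2e^\kappa n/|B|$ classes.*

(b) *We have $\partial(Y\mid Y_D)\le\kappa+1$.*

*Proof.* (a) Choose one element $y\in A$ from each class that meets $A$. A sum $b+y$ with $b\in B$ determines the residue of $y$ and leaves at most two possibilities for its interval. So it has at most two such representations.

(b) Regard $Y_D$ as an element of $\mathbb Z/m\mathbb Z\times\mathbb Z$. The sum $Y_1+Y_2$ leaves at most two values for $Y_{1,D}+Y_{2,D}$. Hence
$$L+\kappa+1\ge\mathbf H(Y_1+Y_2,\,Y_{1,D}+Y_{2,D})\ge\mathbf H(Y_D)+\mathbf H(Y_1+Y_2\mid Y_{1,D},Y_{2,D}).\quad\square$$

The usual larger sieve applies (2.1) to the difference of two random elements. This difference is divisible by $\omega$ with probability at least $e^{-\theta}$, where $\theta$ is the entropy modulo $\omega$. The next proposition gains a large factor over this.

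**Proposition 8.** *There are absolute constants $\eta,c>0$ with the following property. Let $\Lambda=\mathbf H(Y\mid Y_D)\ge\tau L$, and put*
$$R=\lfloor\eta\Lambda/\kappa\rfloor,\qquad\theta_\omega=\mathbf H(Y\bmod\omega\mid Y_D).$$
*Then there are numbers $\pi_\omega\in[0,1]$ such that, for every $x\in\mathbb N$,*
$$\sum_\omega w_\omega\big(\pi_\omega-1_{\omega\mid x}\big)=O(R^2),\tag{2.2}$$
*the sum having finitely many nonzero terms, and such that the following hold.*

(a) *At a large place, $1-\pi_\omega\ll\theta_\omega/R$. At a small place, $\pi_\omega=1$ if $\theta_\omega\le R^2$.*

(b) *If $\theta_\omega\le R^2$, then $\pi_\omega\ge\min\{3/4,\,e^{cR-\theta_\omega}\}$.*

(c) *If $\theta_\omega\le\Lambda-4\kappa$, then $\pi_\omega\ge R^{-3}e^{-\theta_\omega}$.*

*Proof.* We choose absolute constants $M,c_1,\eta$ in this order. Note that $\eta\varepsilon^{-1/3}/2\le R\le1/\varepsilon$, so $R$ is large.

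*The construction.* At each small place, adjoin to $D$ the deepest level with $\theta_\omega\le R^2$. Call the new set $D_0$, and put $\mathcal Y_0=(Y\mid Y_{D_0})$. There are $O_\varepsilon(1)$ small places, so
$$\mathbf H(\mathcal Y_0)\ge\Lambda-O_\varepsilon(1),\qquad\partial(\mathcal Y_0)\le2\kappa.$$
Let $J=R^2$. For $t<J$, pass from $\mathcal Y_t$ to $\mathcal Y_{t+1}=\mathcal Y_t^\pm$. The signs are chosen independently, and $+$ has probability $\frac12(1-1/R)$. Call the sequence of signs *good* if
$$\partial(\mathcal Y_t)\le M\kappa\quad\text{and}\quad\mathbf H(\mathcal Y_t)\ge\Lambda/2\qquad(0\le t\le J).$$

Suppose for a moment that the signs are unbiased. By Lemma 5(a), $\partial(\mathcal Y_t)$ is then a nonnegative supermartingale. It exceeds $M\kappa$ at some time with probability at most $2/M$. Stopped at that time, $\mathbf H(\mathcal Y_t)$ is a martingale with variance at most $JM^2\kappa^2\le M^2\eta^2\Lambda^2$. By Kolmogorov's inequality, the sequence is bad with probability at most $2/M+16M^2\eta^2$.

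The density of the biased law with respect to the unbiased one has second moment $(1+R^{-2})^J\le e$. By the Cauchy–Schwarz inequality, for $M$ large and $\eta$ small, the biased sequence is good with probability at least $0.99$.

Write $\mathcal Y_t=(Y^{(t)}\mid W^{(t)})$. For a good sequence, Lemma 5(b) gives
$$\mathbb P(Y^{(t)}\mid W^{(t)})\le e^{-\Lambda/8}\quad\text{outside an event of probability at most }5M\eta/R.\tag{2.3}$$

Now sample the signs, a uniform $t\in\{0,\dots,J\}$, the variable $W^{(t)}$, and two conditionally independent copies of $Y^{(t)}$. Let $\Delta$ be the difference of these copies. Condition on the event that the sequence is good and $\Delta\ne0$. By (2.3), this event has probability at least $1/3$. Under the conditioned law, define
$$\pi_{(p,j)}=\mathbb P(\operatorname{val}_p\Delta\ge j),\qquad\pi_{(\infty,j)}=\mathbb P(\operatorname{val}_\infty\Delta\ge j-J).$$
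Then (2.2) follows from (2.1).

Given $W^{(t)}$, the variable $Y^{(t)}$ has a fixed residue modulo each finite level of $D_0$. If $(\infty,j)\in D_0$, it also lies in an interval of length $2^{t-j}$. This proves (a) and (b) at small places.

*Proof of (c).* Put $h_0=\mathbf H(Y\bmod\omega\mid Y_{D_0})\le\theta_\omega$. Some class of $D_0$ contains at least $e^{\mathbf H(\mathcal Y_0)}$ elements of $A$. By Lemma 7(a), the classes containing fewer than $e^{\Lambda-3\kappa}$ elements of $A$ have total probability at most $e^{-\kappa}$. Apply (1.3) with $b=e^{-\kappa}$ and $u=e^{3\kappa-\Lambda}$. The contribution of $t=0$ then gives
$$\pi_\omega\ge R^{-3}e^{-h_0}\qquad\text{if }h_0\le\Lambda-4\kappa.\tag{2.4}$$

*Proof of (a) at a large prime $p$.* Let $h_t$ and $g_t$ be the values of $\mathbf H$ and $\partial$ for $\mathcal Y_t$ reduced modulo $\omega$. After a sign $+$ we have $h_{t+1}=h_t+g_t$. After a sign $-$ we have $h_{t+1}\le h_t-g_t$, since the full sum determines the reduced sum. Hence
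$$\mathbb Eh_{t+1}\le\mathbb Eh_t-\mathbb Eg_t/R,\qquad\text{and so}\qquad\sum_{t<J}\mathbb Eg_t\le Rh_0.$$
Since $\frac12\log p\ge R^3$, Lemma 6 gives $\min\{h_t,1\}\ll g_t+h_t/R^3$. The average of $\mathbb E\min\{h_t,1\}$ over $0\le t\le J$ is therefore $O(h_0/R)$. Given the signs and $t$, the two copies differ modulo $\omega$ with probability at most $\min\{h_t,1\}$. The conditioning costs a factor at most $3$, and (a) follows.

*Proof of (b) at a large prime.* Put $R'=c_1R$. For $c_1$ small, (a) gives $\pi_\omega\ge3/4$ when $\theta_\omega\le3R'$. If $\theta_\omega>3R'$ and $h_0<2R'$, then (2.4) suffices. So assume $2R'\le h_0\le R^2$.

Set $x_t=1+(h_t-h_0)/R'$ and $y_t=g_t/R'$. Let $\nu$ be the first time at which $x_t\le y_t$, or $x_t>4$, or $t=J$. For $t<\nu$ we have $1\le h_t\le R^3$, so $y_t\gg1/R'$ by Lemma 6. For the nondecreasing function $\varphi(x)=1-e^{-\max(x,0)}$ and $t<\nu$, the conditional mean of $\varphi(x_{t+1})$ is at most
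$$\tfrac12\big(\varphi(x_t+y_t)+\varphi(x_t-y_t)\big)\le\varphi(x_t)-\tfrac12e^{-4}y_t^2.$$
Thus $\mathbb E\nu\ll R'^2$, and $\mathbb P(\nu=J)\le1/4$ for $c_1$ small. Also $\max\{x_t,0\}$ is a supermartingale up to time $\nu$, so $\mathbb P(x_\nu>4)\le1/4$.

With probability at least $1/2$, therefore, $\nu<J$ and $x_\nu\le y_\nu$. The next sign is $-$ with probability at least $1/2$, and then $x_{\nu+1}\le0$. It follows that, with probability at least $1/5$, the sequence is good and $h_t\le h_0-R'$ for some $t$.

For such a sequence and such a $t$, apply (1.3) with the data of (2.3). Here $2bh_t\le10M\eta R\le R'/2$ if $\eta$ is small. We obtain
$$\pi_\omega\ge\frac1{5(J+1)}\Big(\tfrac12e^{R'/2-h_0}-e^{-\Lambda/8}\Big)\ge e^{R'/4-\theta_\omega}.\qquad\square$$

## 3. Locating a factor

A *state* is a pair $(B,D)$, where $B\subset A$ is nonempty and $D$ is a finite set of levels dividing every element of $B$. Put $\Lambda=\mathbf H(Y\mid Y_D)$. Since $A$ meets at least $e^{L-\Lambda}$ classes, Lemma 7(a) gives
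$$|B|\le2e^{\Lambda+\kappa}.\tag{3.1}$$
The state is *terminal* if $|B|\le e^{\tau L}$ or $\Lambda\le\tau L$. In either case $|B|\le e^{2\tau L}$.

Consider a nonterminal state. Let $X$ be uniform on $B$ and independent of $Y$. With $\theta_\omega$ as in Proposition 8, define
$$\delta_\omega=\mathbb P(\omega\mid X),\qquad\sigma=\sum_\omega w_\omega\min\{\delta_\omega,1-\delta_\omega\}.$$
The *cost* and the *score* of a level $\omega=(v,j)$ are
$$\gamma_\omega=\mathbf H(1_{\omega\mid X}\mid X+Y,\,Y_D)+\delta_\omega1_{v=\infty},\qquad s_\omega=\Big(1+\frac{10\kappa}\Lambda\Big)\delta_\omega\theta_\omega-\gamma_\omega.$$
A positive score requires $\delta_\omega\theta_\omega>0$, so only finitely many levels have one. Write $s_\omega^+=\max\{s_\omega,0\}$.

**Proposition 9.** *At every nonterminal state, $\sigma>0$ and*
$$\sum_\omega w_\omega s_\omega^+\gg\varepsilon^{-1/3}\sigma.\tag{3.2}$$

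*Proof.* Take $R$ and $\pi_\omega$ from Proposition 8, and drop the subscript $\omega$. We claim that at every level
$$\pi-\delta+Cs^+/R\ge\tfrac12\min\{\delta,1-\delta\},\tag{3.3}$$
with an absolute constant $C$.

*Case 1: $\delta\ge1/2$.* Put $a=1-\delta$. We may assume $1-\pi>a/2$, and it suffices to show $s\gg R(1-\pi)$.

At a small place, Proposition 8(a) gives $\theta>R^2$. Hence $s\ge R^2/2-2$.

At a large place, Proposition 8(a) gives $\theta\gg R(1-\pi)\gg Ra$. Fix the value of $Y_D$ and apply Lemma 3 to $X$ and $Y$ modulo $\omega$. Take $E=\{\omega\nmid X\}$, $u_0=0$, $v_0$ a most likely value, and the parameter in (1.1) equal to $16$. Averaging gives $\gamma\le O(a)+\theta/8$. Hence $s\ge\theta/4$.

*Case 2: $\delta<1/2$.* We may assume $\pi<3\delta/2$, and it suffices to show $s\gg R\delta$. Since $\gamma\le\mathbf h(\delta)+\delta$,
$$s/\delta\ge\theta-\log(1/\delta)-2+10\kappa\theta/\Lambda.$$
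There are three ranges for $\theta$.

- If $\theta\le R^2$, then Proposition 8(b) gives $\theta-\log(1/\delta)\ge cR-1$.
- If $R^2<\theta\le\Lambda-4\kappa$, then Proposition 8(c) gives $\theta-\log(1/\delta)\ge-3\log R-1$, while $10\kappa\theta/\Lambda\ge5\eta R$.
- If $\theta>\Lambda-4\kappa$, then $\delta\ge1/|B|$ and (3.1) give $\theta-\log(1/\delta)\ge-5\kappa-1$, while $10\kappa\theta/\Lambda\ge9\kappa$.

In each range $s/\delta\gg R$. This proves (3.3).

Multiply (3.3) by $w_\omega$ and sum. By (2.2), averaged over $x\in B$,
$$\frac CR\sum_\omega w_\omega s_\omega^+\ge\frac\sigma2-O_\varepsilon(1).$$
It remains to see that $\sigma$ is large. Let $m_p$ be an integer median of $\operatorname{val}_pX$. At least half of the elements $x\in B$ satisfy
$$\sum_p|\operatorname{val}_px-m_p|\log p\le2\sigma.$$
Such an $x$ equals $(a/b)\prod p^{m_p}$ for positive integers $a,b\le e^{2\sigma}$. Thus $e^{\tau L}<|B|\le2e^{4\sigma}$, and the error term is negligible. Finally $R\gg\varepsilon^{-1/3}$. $\square$

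Now let $X$ be uniform on $A$. The *search for $X$* is the following random process. It starts at $(A,\emptyset)$. At a nonterminal state, let $W$ be the total weight of the levels of positive score. Choose one of these levels $\omega$ with probability $w_\omega/W$, using fresh randomness, and ask whether $\omega\mid X$. Replace $B$ by the set of its elements that give the same answer. If the answer is yes, also adjoin $\omega$ to $D$.

Each step shrinks $B$ or strictly refines the partition of $A$ into classes. So the search reaches a terminal state in a bounded number of steps. Given the history, $X$ is always uniform on $B$.

**Lemma 10.** *The expected sum of the scores of the chosen levels is $O(\kappa\log(1/\varepsilon))$.*

*Proof.* Let $Y$ be independent of $X$ and of the search. An observer who knows $X+Y$ is shown, step by step, the chosen level, the answer, and the new value of $Y_D$.

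The choice of level carries no information. After the answer yes, $X+Y$ determines $Y\bmod\omega$ at a finite place and leaves two possibilities at $\infty$. So a step reveals at most $\gamma_\omega$ to the observer, on average. By the chain rule,
$$L-\kappa\le\mathbf H(Y\mid X+Y)\le\mathbb E\sum\gamma_\omega+\mathbb E\Lambda_{\rm end}.$$
The expected decrease of $\Lambda$ in one step is $\delta_\omega\theta_\omega$. Hence
$$\mathbb E\sum(\delta_\omega\theta_\omega-\gamma_\omega)\le\kappa.$$

The remaining part of the score has expected sum $10\kappa\,\mathbb E\sum_t(\Lambda_t-\Lambda_{t+1})/\Lambda_t$. Every step starts with $\tau L<\Lambda_t\le L$, so the last sum is at most $1+\log(1/\tau)$. $\square$

**Proposition 11.** *Let $X,Z$ be independent and uniform on $A$, and put $T=XZ$. There is a random variable $\Theta$, determining sets $B,B'\subset A$, with the following properties.*

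(a) *Given $\Theta$, the pair $(X,Z)$ is uniform on $B\times B'$.*

(b) *We have $\mathbf H(X\mid T)\le\mathbf H(X\mid T,\Theta)+O\big(\varepsilon^{4/3}L\log(1/\varepsilon)\big)$.*

(c) *With probability at least $1-2e^{-\tau L}$, every $x\in B$ with $T/x\in B'$ satisfies $|A\cap(x/X)A|\ge ne^{-3\tau L}$.*

*Proof.* Run independent searches for $X$ and $Z$. Primes will denote quantities belonging to the second search. Interleave the two searches by advancing the first with probability $W/(W+W')$, and the second otherwise. Stop as soon as one of them is terminal. Let $\Theta$ be the transcript and $B,B'$ the current sets. Then (a) is clear.

Put $T^*=(T,\operatorname{val}_\infty X+\operatorname{val}_\infty Z)$. Given $T$, this takes at most two values. It determines $\operatorname{val}_vX+\operatorname{val}_vZ$ at every place.

In each step the question is chosen independently of $(X,Z)$, given the history. Apply Lemma 4 at every place, and then Proposition 9. The mean entropy of the answer, given $T^*$, the history and the question, is
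$$\ll\frac{\sigma+\sigma'}{W+W'}\ll\varepsilon^{1/3}\,\frac{\sum w_\omega s_\omega^++\sum w_\omega(s'_\omega)^+}{W+W'}.$$
The last fraction is the expected score of the step. All chosen levels have positive score, so Lemma 10 also bounds the expected total score of the interleaved process. By the chain rule,
$$\mathbf H(X\mid T^*)-\mathbf H(X\mid T^*,\Theta)\ll\varepsilon^{1/3}\kappa\log(1/\varepsilon).$$
This gives (b).

For (c), let $B_X$ be the final set of the complete search for $X$. Then $|B_X|\le e^{2\tau L}$, and $(X,B_X)$ is independent of $Z$. For fixed $X$ and $x$, the probability that $XZ/x\in A$ is $|A\cap(x/X)A|/n$. So the probability that some $x\in B_X$ has both $T/x\in A$ and $|A\cap(x/X)A|<ne^{-3\tau L}$ is at most $e^{-\tau L}$.

The same holds with $X$ and $Z$ exchanged. Now $B=B_X$ or $B'=B_Z$. In the second case put $z=T/x$, and note that $z/Z=X/x$ and $|A\cap\mu A|=|A\cap\mu^{-1}A|$. $\square$

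## 4. Popular ratios

For a positive rational number $\mu$, put $\|\mu\|=\operatorname{dist}(Y;\mu Y)$. The triangle inequality gives $\|\mu\mu'\|\le\|\mu\|+\|\mu'\|$. Moreover,
$$|A\cap\mu A|\ge ne^{-t}\quad\Longrightarrow\quad\|\mu\|\le t+2\kappa.\tag{4.1}$$
Indeed, if $U$ is uniform on $A\cap\mu A$, then $-U$ is within distance $\kappa+t/2$ of both $Y$ and $\mu Y$.

**Proposition 12.** *Let $\mathcal G=\{\mu\mid\|\mu\|\le L/10\}$. To every prime $p$ and every $\mu\in\mathcal G$ one can attach a positive integer $\rho_p(\mu)$ with the following properties.*

(a) *Once $\operatorname{val}_q\mu$ is fixed for all primes $q<p$, the numbers $\rho_p(\mu)$ and $\operatorname{val}_p\mu$ determine each other.*

(b) *We have $\rho_p(\mu)\ll L^2$ for every $p$, and*
$$\sum_{p>p_0}\Big(\sqrt{\rho_p(\mu)}-1\Big)\ll\kappa.\tag{4.2}$$

*Proof.* Fix $\mu\in\mathcal G$. Consider any finite chain of fractional ideals $\mathbb Z+\mu\mathbb Z=I_0\supset I_1\supset\cdots$ in which each step has prime index. Put
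$$a_l=\mathbf H(Y\bmod I_l\mid Y\bmod I_{l-1}),$$
and define $a_l'$ in the same way for $\mu Y$.

Expand $\mathbf H(Y_1-\mu Y_2)$ along the chain, with a last term for the entropy remaining at its end. In each term, condition on the preceding residues of both summands. The $l$th term is then at least $\max\{a_l,a'_l\}$, and the last term is at least the larger of the two remaining entropies. Hence
$$\sum_l|a_l-a_l'|\le2\|\mu\|\le L/5.\tag{4.3}$$
Expanding $\mathbf H(Y_1+Y_2)$ in the same way gives $\sum g_l\le\kappa$. Here $g_l$ is the value of $\partial$ for the $l$th digit of $Y$ given the preceding ones. This digit takes values in $\mathbb Z/p\mathbb Z$, where $p$ is the index of the step.

Let $c_2$ be a small absolute constant, and put $t_p=\min\{c_2/\varepsilon,\frac12\log p\}$. Call $a_l$ *thick* if $a_l\ge t_p$, and *thin* otherwise. By Lemma 6, a thin $a_l$ satisfies $a_l\ll(c_2/\varepsilon)g_l$. So the thin $a_l$ have sum $O(c_2L)$. The same holds for the $a'_l$. Together with (4.3), this shows that
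$$\sum_l\max\{a_l,a_l'\}\le L/2\tag{4.4}$$
for every chain in which no step has both entropies thick.

We now build such a chain, treating the primes in increasing order. At the prime $p$, keep replacing $I$ by $pI$ until the next step would have both entropies thick. This must happen. Otherwise $Y\bmod I$ would eventually determine $Y$, so that $\sum a_l=L$, contrary to (4.4).

When we reach $p$, write $I\cap\mathbb Z=m\mathbb Z$ and $\mu^{-1}I\cap\mathbb Z=m'\mathbb Z$. Both $m$ and $m'$ are composed of primes less than $p$. Put
$$\alpha_j=\mathbf H(Y\bmod mp^{j+1}\mid Y\bmod mp^j)\qquad(j\ge0),$$
and $\alpha_j=0$ for $j<0$. Define $\alpha'_j$ similarly from $m'$. A step starting at $\operatorname{val}_pI=j$ has the two entropies $\alpha_j$ and $\alpha'_{j-\operatorname{val}_p\mu}$. By induction on $p$, the integers $m,m'$ depend only on the $\operatorname{val}_q\mu$ with $q<p$.

Suppose we stop at $j$. Then $j$ is the $i$th thick index of $\alpha$, and $j-\operatorname{val}_p\mu$ is the $i'$th thick index of $\alpha'$, for some $i,i'\ge1$. Given $m$ and $m'$, the pair $(i,i')$ and $\operatorname{val}_p\mu$ determine each other.

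Enumerate the pairs of positive integers in order of increasing sum, and let $\rho_p(\mu)$ be the position of $(i,i')$. Then (a) holds, and $\sqrt{\rho_p}-1\le i+i'-2$. Exactly $i+i'-2$ of the steps taken at $p$ have a thick entropy. By (4.4),
$$\sum_pt_p\big(\sqrt{\rho_p}-1\big)\le L/2.$$
Since $t_p\gg1$ for all $p$ and $t_p=c_2/\varepsilon$ for $p>p_0$, this gives (b). $\square$

Let $F\subset\mathbb N$ be finite, and let $X$ be uniform on $F$. Given the $\operatorname{val}_qX$ with $q<p$, list the possible values of $\operatorname{val}_pX$ in order of decreasing conditional probability. Let $r_p$ be the position of the actual value. The $r$th value in the list has probability at most $1/r$, so we always have
$$\sum_p\mathbb E\log r_p\le\log|F|.\tag{4.5}$$

**Proposition 13.** *Suppose there is $x_0$ with $\|x/x_0\|\le4\tau L$ for all $x\in F$. Then*
$$\sum_p\mathbb E\log r_p\ll\varepsilon^{4/3}L\log^3(1/\varepsilon).\tag{4.6}$$

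*Proof.* Ordering by decreasing probability minimizes the mean of every increasing function of the position. Applying Proposition 12 to $X/x_0$, we get
$$\sum_{p\le p_0}\mathbb E\log r_p=O_\varepsilon(\log L),\qquad\sum_{p>p_0}\mathbb E(\sqrt{r_p}-1)\ll\kappa.\tag{4.7}$$

Put $q_p=\mathbb P(r_p\ge2)$ and $m=\lfloor1/(40\tau)\rfloor$. Let $s\le m/2$ be a power of $2$, and put $k=\lfloor m/s\rfloor$. Take independent copies $X_1,\dots,X_s$ of $X$, and independent uniform exponents $k_1,\dots,k_s\in\{1,\dots,k\}$. Then
$$\mu=\prod_{l=1}^s(X_l/x_0)^{k_l}\in\mathcal G.$$

Condition on the exponents and on the valuations of all the $X_l$ at primes less than $p$. Let $\beta$ be the sum of the squares of the conditional probabilities of the values of $\operatorname{val}_p\mu$. By Proposition 12(a) and the Cauchy–Schwarz inequality, $\rho_p(\mu)\le j$ has conditional probability at most $\sqrt{j\beta}$. Take $j=1$ if $\beta\ge1/16$, and $j=\lfloor1/(4\beta)\rfloor$ otherwise. In both cases the conditional mean of $\sqrt{\rho_p(\mu)}-1$ is $\gg\beta^{-1/2}-1$.

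To estimate $\mathbb E\beta$, resample each $\operatorname{val}_pX_l$ given the earlier valuations of $X_l$. All $s$ values are unchanged with probability at most $y=(1-q_p)^s$. If one of them changes, then $\operatorname{val}_p\mu$ is unchanged with probability at most $1/k$ over the exponents. By Jensen's inequality,
$$\mathbb E\Big(\sqrt{\rho_p(\mu)}-1\Big)\gg\Big(y+\frac{1-y}k\Big)^{-1/2}-1.\tag{4.8}$$

If $q_p\le m^{-1/2}$, choose $s\in(\sqrt m/2,\sqrt m]$. The right-hand side of (4.8) is then $\gg1-y\gg q_p\sqrt m$.

If $q_p>m^{-1/2}$, choose $s\in[q_p^{-1}\log m,\,2q_p^{-1}\log m)$. Then $y\le1/m$, and the right-hand side is $\gg\sqrt k\gg q_p\sqrt{m/\log m}$.

Summing (4.2) over the $O(\log m)$ choices of $s$, we obtain
$$\sum_{p>p_0}q_p\ll\kappa\,m^{-1/2}\log^{3/2}m\ll\varepsilon^{4/3}L\log^{3/2}(1/\varepsilon).\tag{4.9}$$
Finally, considering $r\le\varepsilon^{-2}$ and $r>\varepsilon^{-2}$ separately gives
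$$\log r\ll1_{r\ge2}\log(1/\varepsilon)+\varepsilon^{2/3}(\sqrt r-1).$$
Now (4.6) follows from (4.7) and (4.9). $\square$

## 5. Proof of Theorems 1 and 2

*Proof of Theorem 2.* Take $\Theta$ from Proposition 11. Given $(T,\Theta)$, the variable $X$ is uniform on
$$F=\{x\in B\mid T/x\in B'\}.$$
Define the positions $r_p$ with respect to this set. By Proposition 11(c) and (4.1), $F$ satisfies the hypothesis of Proposition 13 with probability at least $1-2e^{-\tau L}$. Using (4.5) for the other sets $F$, we get
$$\sum_p\mathbb E\log r_p\ll\varepsilon^{4/3}L\log^3(1/\varepsilon).\tag{5.1}$$

Put $V_p=\operatorname{val}_pX$ and $U_p=\operatorname{val}_pZ$. Let $\mathcal P_p$ consist of $\Theta$ and all $V_q,U_q$ with $q<p$. Since $T$ and $V_q$ determine $U_q$,
$$\mathbf H(X\mid T,\Theta)=\sum_p\mathbf H(V_p\mid T,\mathcal P_p).$$
Let $E_p$ be the event $r_p\ge2$. Since $\sum_{r\ge2}r^{-2}<1$, we have $\mathbf H(r_p\mid1_{E_p})\le2\,\mathbb E\log r_p$. Therefore
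$$\mathbf H(V_p\mid T,\mathcal P_p)\le\mathbf H(1_{E_p}\mid U_p+V_p,\mathcal P_p)+2\,\mathbb E\log r_p.\tag{5.2}$$

Fix a value of $\mathcal P_p$. By Proposition 11(a), $U_p$ and $V_p$ are then independent. Let $u_0,v_0$ be their most likely values. The event $U_p+V_p=u_0+v_0$ is determined by $T$. On this event, the best guess for $V_p$ given $T$ fails no more often than the guess $v_0$. The latter fails only if both $U_p\ne u_0$ and $V_p\ne v_0$.

So Lemma 3 applies to $E_p$, and we take $R=\varepsilon^{-2}$. Since $\mathbb P(E_p)\ll\mathbb E\log r_p$, inequality (5.2) becomes
$$\mathbf H(V_p\mid T,\mathcal P_p)\ll\log(1/\varepsilon)\,\mathbb E\log r_p+\varepsilon^2\big(\mathbf H(V_p\mid\mathcal P_p)+\mathbf H(U_p\mid\mathcal P_p)\big).$$
The entropies on the right have sum at most $2L$ over all $p$. By (5.1),
$$\mathbf H(X\mid T,\Theta)\ll\varepsilon^{4/3}L\log^4(1/\varepsilon).$$
Proposition 11(b) now gives (0.6). $\square$

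*Proof of Theorem 1.* One of $A\cap\mathbb N$ and $(-A)\cap\mathbb N$ has at least $(|A|-1)/2$ elements. Call it $A_1$. For large $|A|$ we have $|A_1+A_1|\le|A_1|^{1+2\varepsilon}$. If $X,Z$ are independent and uniform on $A_1$, then
$$\log|AA|\ge\mathbf H(XZ)=2\log|A_1|-\mathbf H(X\mid XZ).$$
Apply Theorem 2 with $2\varepsilon$ in place of $\varepsilon$, and adjust $C$ and $\varepsilon_0$. $\square$

## 6. The example

We close by indicating why the proof does not apply to the sets in (0.4). These have the form $A=GP$, where $G$ is a box in the unit lattice of a totally real field and $P$ is a box in its ring of integers [B-S-S-Z]. For fixed $\varepsilon$, the degree of the field is proportional to $\log|A|$.

Our argument spends $O_\varepsilon(1)$ entropy at each small place in Proposition 8, and $O(\log L)$ at each small prime in (4.7). This is harmless over $\mathbb Q$, where the number of small places depends only on $\varepsilon$. In the example, the number of infinite places is proportional to $\log|A|$, and they carry all the multiplicative structure of $G$.
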